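\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{Scal}}
\newcommand{\hess}{\mathrm{Hess}}
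\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\hnabla}{\widehat{\nabla}}
\newcommand{\lhat}{\hat{\ell}}

\begin{document}

\title[A positive mass theorem for nearly round conformal infinity]
{A positive mass theorem for\\
asymptotically hyperbolic initial data\\
with nearly round conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every metric on the sphere which is close to the round one is the conformal infinity of a static vacuum spacetime with negative cosmological constant. We prove that these spacetimes are ground states. More precisely, a complete $n$-manifold with scalar curvature at least $-n(n-1)$ which is asymptotic to the static slice has non-negative mass relative to it, and the mass vanishes only if the two are isometric. The manifold need not be close to the static slice in the interior. Its topology is arbitrary for $n=3$, and its universal cover is assumed to be spin for $n\geq 4$. In general the backgrounds have neither Killing spinors nor spatial symmetries. The proof is a nonlinear version of Witten's argument, in which the spinor itself determines a map to the background.
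\end{abstract}


\maketitle

\section{Introduction}

An {\em initial data set} for Einstein's equations is a Riemannian manifold $(M,g)$ of dimension $n\geq 3$ together with a symmetric 2-tensor $K$. When the cosmological constant is $\Lambda=-n(n-1)/2$, its energy and momentum densities are given by the constraint equations
\[
2\mu=\scal^g+n(n-1)+(\tr^gK)^2-|K|_g^2,\qquad J=\divg^gK-d(\tr^gK).
\]
If the data are {\em maximal}, that is $\tr^gK=0$, then the dominant energy condition $\mu\geq|J|_g$ implies
\begin{equation}\label{eqScalBound}
\scal^g\geq-n(n-1).
\end{equation}

For $\Lambda<0$ the geometry of the timelike conformal boundary is a boundary condition which can be chosen freely. If the boundary is $-dt^2+\gamma$ for a Riemannian metric $\gamma$, then there is a conserved energy. It is measured relative to a static vacuum spacetime $-V^2dt^2+b$ with the same boundary, by a flux integral of $g-b$ against the lapse $V$, see Chru\'sciel and Herzlich \cite{CH} and Michel \cite{Michel}. We call this energy the {\em mass}. Static solutions are critical points of the mass, and the basic question is whether they are {\em ground states}, that is whether they minimize it among all physically reasonable initial data.

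When $\gamma$ is the round metric $\sigma$ on $S^{n-1}$, the metric $b$ is hyperbolic and the answer is the hyperbolic positive mass theorem. For spin manifolds it follows by adapting Witten's argument \cite{Witten}, see Min-Oo \cite{MinOo}, Andersson and Dahl \cite{AD}, Wang \cite{Wang}, and \cite{CH}. The spin assumption was removed in \cite{ACG,CD,Sakovich,HKLZ}. Several of these works rely on the density theorem of Dahl and Sakovich \cite{DS}, and the result in all dimensions uses the work of Brendle and Wang \cite{BW}. When $\gamma$ is a flat metric on a torus, Horowitz and Myers \cite{HM} conjectured that the ground state is the anti-de~Sitter soliton. Under the assumption \eqref{eqScalBound} and a topological condition this was proved for $n\leq 7$ by Brendle and Hung \cite{BH}. For boundaries which are hyperbolic surfaces see Lee and Neves \cite{LN}.

In all these cases $\gamma$ has constant curvature and the background is explicit. Static solutions are much more plentiful. Following the method of Graham and Lee \cite{GL,Lee}, Anderson, Chru\'sciel, and Delay \cite{ACD1,ACD2} constructed one for every $\gamma$ near $\sigma$. In holography such solutions are taken to describe the vacuum of a field theory on a curved space, see for example \cite{HW}. Positivity of certain holographic energies for more general boundaries has been obtained from the linear Witten equation by Cheng and Skenderis \cite{CS} and by Chru\'sciel and Wutte \cite{CW}. However, that method can be sharp only on backgrounds with Killing spinors, and these are absent as soon as the curvature of $\gamma$ is not constant. Minimal hypersurface methods in turn use a foliation of the background by totally geodesic hypersurfaces. To our knowledge, the ground state property has not been established for any open set of metrics $\gamma$.

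In this paper we establish it for a neighbourhood of the round metric. The terminology is explained in Section~\ref{secPrelim}.

\begin{theorem}\label{thMain}
Let $n\geq3$ and $0<\alpha<1$. Every smooth metric $\gamma$ on $S^{n-1}$ which is sufficiently close to $\sigma$ in $C^{2,\alpha}$ is the conformal infinity of a static background $(b,V)$ on the ball $B$ with the following property.

Let $(M,g)$ be a complete connected $n$-manifold with $\scal^g\geq-n(n-1)$ which has an end asymptotic to $(b,V)$. If $n\geq 4$, assume that the universal cover of $M$ is spin. Then the mass of this end satisfies
\[
\cM_{(b,V)}(g)\geq0,
\]
and equality implies that $(M,g)$ is isometric to $(B,b)$.
\end{theorem}

The smallness assumption concerns only the boundary metric, and the neighbourhood does not depend on $(M,g)$. Away from the given end the geometry is unrestricted, and there may be further complete ends. In particular, in $3+1$ dimensions the static solution minimizes the energy among all maximal initial data sets satisfying the dominant energy condition. We also show that the mass is strictly positive in the presence of a horizon, and that balls in $(B,b)$ are rigid among fill-ins of their boundaries. We do not treat general non-maximal data, non-spin manifolds of dimension $n\geq4$, or metrics $\gamma$ far from $\sigma$.

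The theorem does not follow from the round case by continuity, since any perturbation of the background introduces errors, while the inequality to be proved is sharp. Our argument can be outlined as follows. We use spinors with values in the Clifford algebra. The values taken by the Killing spinor of hyperbolic space, in all frames, form a submanifold $\cG$ of this algebra. A spinor field on $M$ with values near $\cG$ determines a frame on $M$ and a map $y$ from $M$ to the ball. We use $y$ to pull the background back to $M$ and to correct both the Killing connection and Witten's boundary form. The static equations cancel all errors of first order. The remaining errors are quadratic with a small coefficient, uniformly up to infinity, and are absorbed by a Hardy inequality for the distance of the spinor from $\cG$. Where the spinor is far from $\cG$ the corrections are switched off, so that $y$ need not be defined globally.

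Several ingredients are classical. The frame identity in Lemma~\ref{lemFrame} is a relative form of the Sparling identity underlying Nester's version \cite{Nester} of Witten's proof. Clifford algebra valued spinors are taken from \cite{LM}, and the scheme as a whole is modelled on Weierstrass' fields of extremals. Maps to the model space are built from almost parallel objects in the stability theorems of Dong and Song \cite{DongSong} and Wang and Zhang \cite{WZ}.

The paper is arranged as follows. Section~\ref{secPrelim} introduces the backgrounds, the mass, and our conventions for spinors. In Section~\ref{secFrames} we explain how a spinor determines a frame and a map. The divergence identity and the Hardy inequality are derived in Section~\ref{secIdentity}, and positivity of the mass is proved in Section~\ref{secPositivity}. Section~\ref{secCorners} deals with corners and boundaries, and Section~\ref{secRemarks} contains some further comments. Two auxiliary results are placed in Appendices~\ref{appRetraction} and~\ref{appStatic}.

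\section{Preliminaries}\label{secPrelim}

Repeated indices are summed. The constants $C,c>0$ depend only on $n$ unless stated otherwise, and $\varepsilon$ is always assumed to be small in terms of $n$.

\subsection{Static backgrounds}

Let $B\subset\bR^n$ be the open unit ball with coordinates $y^m$ and Euclidean metric $\delta$. We set
\[
\rho=\frac{1-|y|^2}{2},\qquad b_0=\rho^{-2}\delta,\qquad V_0=\frac{1+|y|^2}{1-|y|^2},
\]
so that $b_0$ is the hyperbolic metric and $-V_0^2dt^2+b_0$ is anti-de~Sitter spacetime.

\begin{definition}
A {\em static background} is a smooth metric $b$ on $B$ together with a smooth function $V>0$ such that
\begin{equation}\label{eqStatic}
\scal^b=-n(n-1),\qquad \hess^bV-(\Delta^bV)b-V\ric^b=0.
\end{equation}
It is {\em $\varepsilon$-round} if $\bar b=\rho^2b$ and $\bar V=\rho V$ extend to $\overline B$ with
\[
\|\bar b-\delta\|_{C^2(\overline B)}+\|\bar V-\rho V_0\|_{C^2(\overline B)}\leq\varepsilon .
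\]
Its {\em conformal infinity} is the restriction $\gamma$ of $\bar V^{-2}\bar b$ to $S^{n-1}$.
\end{definition}

The following existence result is known, see Appendix~\ref{appStatic}.

\begin{proposition}\label{propExistence}
Given $\varepsilon>0$ and $0<\alpha<1$, every smooth metric on $S^{n-1}$ which is sufficiently close to $\sigma$ in $C^{2,\alpha}$ is the conformal infinity of an $\varepsilon$-round static background.
\end{proposition}

From now on we fix an $\varepsilon$-round static background. Then $b$ is complete with bounded curvature, and $|dV|_b+|\hess^bV|_b\leq CV$. Let $\bar f_i=\bar b^{-1/2}\partial_i$ be the symmetric $\bar b$-orthonormal frame, with coframe $\bar\theta^i$ and connection forms $\bar\beta_{ij}$. Then $f_i=\rho\bar f_i$ is $b$-orthonormal with coframe $\theta^i=\rho^{-1}\bar\theta^i$, and its connection forms $\beta_{ij}=b(f_i,\nabla f_j)$ are
\[
\beta_{ij}=\bar\beta_{ij}+\bar f_i(\log\rho)\bar\theta^j-\bar f_j(\log\rho)\bar\theta^i .
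\]
We write $V_i=f_i(V)$, $\lambda=V/V_0$, and
\begin{align*}
v_i&=V_i/V=\rho\bar f_i(\log\bar V)-\bar f_i(\rho),\\
\hat\beta_{ij}&=\beta_{ij}+v_i\theta^j-v_j\theta^i
=\bar\beta_{ij}+\bar f_i(\log\bar V)\bar\theta^j-\bar f_j(\log\bar V)\bar\theta^i .
\end{align*}
Observe that the singular terms cancel in $\hat\beta$. An index $0$ marks the corresponding objects for $(b_0,V_0)$. These formulas show that the functions
\begin{equation}\label{eqSmall}
\lambda-1,\quad f_k(\lambda),\quad v_i-v^0_i,\quad(\hat\beta_{ij}-\hat\beta^0_{ij})(\partial_m),\quad(\beta_{ij}-\beta^0_{ij})(f_k),\quad\theta_0^i(f_k)-\delta^i_k
\end{equation}
all have Euclidean $C^1(B)$ norm at most $C\varepsilon$.

\subsection{The mass functional}

\begin{definition}\label{defEnd}
An {\em end asymptotic to $(b,V)$} of a Riemannian manifold $(M,g)$ is a component $E$ of the complement of a compact set, together with a diffeomorphism $\Phi:E\to\{r_0<|y|<1\}$, such that $h=\Phi_*g-b$ satisfies
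\[
|h|_b+|\nabla^bh|_b=O(\rho^\tau)\quad\text{for some }\tau>\tfrac n2,
\]
and $V(\scal^g+n(n-1))$ is integrable over $E$. Its {\em mass} is
\[
\cM_{(b,V)}(g)=\frac1{2(n-1)\omega_{n-1}}\lim_{r\to1}\int_{\{|y|=r\}}\bU(\nu)\,d\mu^b,
\]
where $\omega_{n-1}$ is the volume of $(S^{n-1},\sigma)$, $\nu$ is the outer unit normal, and
\[
\bU=V(\divg^bh-d\tr^bh)+(\tr^bh)\,dV-h(\nabla^bV,\cdot).
\]
\end{definition}

We need a nonlinear version of $\bU$. Suppose that on an open subset of $(M,g)$ we are given a smooth map $y$ to $B$ and an orthonormal frame $e_i$, with coframe $e^i$ and connection forms $\omega_{ij}=g(e_i,\nabla e_j)$. Functions on $B$ are composed with $y$ without further notice. Define the 1-forms
\[
\zeta^i=y^*\theta^i-e^i,\qquad\Gamma_{ij}=\omega_{ij}-y^*\beta_{ij},\qquad
\Theta_{ij}=V\Gamma_{ij}-V_i\zeta^j+V_j\zeta^i,
\]
and the vector field $S=\Theta_{ij}(e_j)e_i$. In terms of $\hat\beta$ we have
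\begin{equation}\label{eqS}
S=V\big((\omega_{ij}-y^*\hat\beta_{ij})(e_j)+(n-1)v_i\big)e_i .
\end{equation}

\begin{lemma}\label{lemFrame}
We have
\[
\divg^gS=\tfrac12V(\scal^g+n(n-1))+\cQ(\Gamma,\zeta),
\]
where $\cQ$ is a quadratic form in the components of $(\Gamma,\zeta)$, depending only on $y$, and $|\cQ|\leq CV(|\Gamma|^2+|\zeta|^2)$.
\end{lemma}

\begin{proof}
Let $d^\omega$ be the exterior covariant derivative of $g$, and let $\Omega$ and $\Omega^b$ be the curvature forms of $g$ and $b$. Since $\Theta_{ij}$ is skew, $\divg S=\frac12(d^\omega\Theta)_{ij}(e_i,e_j)$. With $V_{ij}=\hess^bV(f_i,f_j)$, the structure equations give
\begin{align*}
d^\omega\Gamma_{ij}&=\Omega_{ij}-y^*\Omega^b_{ij}+\Gamma_{ik}\wedge\Gamma_{kj},&
d^\omega\zeta^j&=\Gamma_{jk}\wedge(e^k+\zeta^k),\\
d^\omega V_i&=V_{ik}(e^k+\zeta^k)+\Gamma_{ik}V_k,&
dV&=V_k(e^k+\zeta^k).
\end{align*}
Modulo terms which are quadratic in $(\Gamma,\zeta)$, the contribution of $V\Gamma_{ij}$ to $\divg S$ is therefore
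\[
\tfrac12V(\scal^g-\scal^b)-V\ric^b_{ij}\zeta^j(e_i)+V_i\Gamma_{ij}(e_j),
\]
and the contribution of $-V_i\zeta^j+V_j\zeta^i$ is
\[
-(\Delta^bV)\zeta^j(e_j)+V_{ij}\zeta^j(e_i)-V_i\Gamma_{ij}(e_j).
\]
In the sum the terms with $\Gamma$ cancel, and the terms with $\zeta$ cancel by \eqref{eqStatic}.
\end{proof}

On an end asymptotic to $(b,V)$ we take $y=\Phi$ and $e_i=(1+h)^{-1/2}f_i$, where $h$ is viewed as an endomorphism. We call this the {\em asymptotic frame}. Up to terms of order $\rho^{2\tau}$ we have
\[
\zeta^i(e_k)=-\tfrac12h_{ik},\qquad\Gamma_{ij}(e_k)=\tfrac12(\nabla^b_jh_{ik}-\nabla^b_ih_{jk}),
\]
and hence $S=\frac12\bU^\sharp+O(V\rho^{2\tau})$. The spheres $\{|y|=r\}$ have area $O(\rho^{1-n})$, and $V\rho^{2\tau}$ is integrable since $2\tau>n$. Thus Lemma~\ref{lemFrame} shows that the limit defining the mass exists, and that
\begin{equation}\label{eqFlux}
\lim_{r\to1}\int_{\{|y|=r\}}g(S,\nu^g)\,d\mu^g=(n-1)\omega_{n-1}\,\cM_{(b,V)}(g).
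\end{equation}

\subsection{Spinors}

Let $\cA$ be the real Clifford algebra of $\bR^n$, with generators $c_i$ satisfying $c_ic_j+c_jc_i=2\delta_{ij}$. We regard $\bR^n$ and $\Spin(n)$ as subsets of $\cA$. The inner product $\langle\phi,\psi\rangle$ is the scalar part of $\psi\tilde\phi$, where the tilde reverses the order of products. Left multiplication by $w\in\bR^n$ is then symmetric, and $|w\psi|=|w||\psi|$.

On a spin manifold, a {\em spinor} is a section of the bundle associated with the left action of $\Spin(n)$ on $\cA$. In a local spin frame $\nabla=d+\frac14\omega_{ij}c_ic_j$. With our sign convention the Dirac operator $D=c_k\nabla_k$ is formally skew-adjoint, and $D^2=-\nabla^*\nabla-\frac14\scal^g$. Define
\[
\hnabla_k\psi=\nabla_k\psi-\tfrac12c_k\psi,\qquad
Q(T)=\sum_k|T_k|^2-|c_kT_k|^2\quad\text{for }T\in\bR^n\otimes\cA,
\]
and let $W$ be the vector field with components
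\[
W_k=\langle\psi,\hnabla_k\psi-c_kc_l\hnabla_l\psi\rangle=-\sum_{l\neq k}\langle\psi,c_kc_l\hnabla_l\psi\rangle
\]
(no sum over $k$). The formula for $D^2$ gives Witten's identity in the form
\begin{equation}\label{eqWitten}
\divg W=Q(\hnabla\psi)+\tfrac14(\scal^g+n(n-1))|\psi|^2 .
\end{equation}

The function
\[
\psi_0:B\to\cA,\qquad\psi_0(y)=\frac{1+y}{\sqrt{1-|y|^2}},
\]
is a Killing spinor of hyperbolic space, that is
\begin{equation}\label{eqKilling}
d\psi_0+\tfrac14\beta^0_{ij}c_ic_j\psi_0=\tfrac12\theta_0^ic_i\psi_0 .
\end{equation}
Indeed, $\frac14\beta^0_{ij}(w)c_ic_j=(wy-yw)/4\rho$ for $w\in\bR^n$, so the left hand side applied to $w$ and multiplied by $\sqrt{2\rho}$ is $w+wy(1+y)/2\rho=w(1+y)/2\rho$. We also record that
\begin{equation}\label{eqSquare}
\psi_0\tilde\psi_0=V_0+V^0_ic_i,\qquad|\psi_0|^2=V_0 .
\end{equation}

\section{Spinors as frames and maps}\label{secFrames}

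The central object of the proof is the set
\[
\cG=\{u\psi_0(y)\mid u\in\Spin(n),\ y\in B\}\subset\cA .
\]
Let $\ell(\psi)=\dist(\psi,\cG)$. We say that a smooth function $f$ on an open subset of $\cA\setminus\{0\}$, with values in a finite dimensional vector space, is a {\em symbol of order $m$} if $|\partial^jf|\leq C_j|\psi|^{m-j}$ for all $j\geq0$. Here $\partial$ denotes differentiation in $\cA$. The next lemma is proved in Appendix~\ref{appRetraction}.

\begin{lemma}\label{lemRetraction}
The map $(u,y)\mapsto u\psi_0(y)$ is a diffeomorphism from $\Spin(n)\times B$ onto the closed submanifold $\cG$. There is $\delta_0\in(0,\frac16)$ such that each point of
\[
\cU=\{\psi\in\cA\mid\ell(\psi)<3\delta_0|\psi|\}
\]
has a unique nearest point $\pi\psi=u(\psi)\psi_0(y(\psi))$ in $\cG$. On $\cU$ the map $\pi$ is a symbol of order $1$, and $u$ and $y$ are symbols of order $0$.
\end{lemma}

Since $\cG$ is invariant under $\Spin(n)$, equation \eqref{eqKilling} shows that
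\begin{equation}\label{eqTangent}
c_ic_j\psi\ \ (i\neq j)\quad\text{and}\quad c_i\psi\quad\text{are tangent to $\cG$ at every }\psi\in\cG .
\end{equation}

All maps on $\cA$ which we use are equivariant under $\Spin(n)$. Such a map $f$ can be applied to a spinor $\psi$, and then $\nabla_k(f(\psi))=\partial f[\nabla_k\psi]$. In particular, on the set where $\psi$ takes values in $\cU$ we obtain a map $y=y(\psi)$ to $B$ and an orthonormal frame $e_i=uc_iu^{-1}$. We call these the map and the frame {\em determined by $\psi$}.

If $\psi$ takes values in $\cG$, then it is equal to $\psi_0(y)$ in the spin frame which it determines. Consequently
\begin{equation}\label{eqJet}
\nabla_k\psi=d\psi_0(dy(e_k))+\tfrac14\omega_{ij}(e_k)c_ic_j\psi_0,
\end{equation}
and by \eqref{eqKilling}
\begin{equation}\label{eqJetHyp}
\hnabla\psi=\big(\tfrac14\Gamma^0_{ij}c_ic_j+\tfrac12\zeta_0^ic_i\big)\psi_0 .
\end{equation}
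Here $\Gamma^0$ and $\zeta_0$, as well as $S^0$ below, are formed with the background $(b_0,V_0)$.

\begin{lemma}\label{lemWS}
If $\psi$ takes values in $\cG$, then $W=\frac12S^0$.
\end{lemma}

\begin{proof}
For $k\neq l$ the scalar part of $c_kc_lc_ic_j$ is $\delta_{kj}\delta_{li}-\delta_{ki}\delta_{lj}$. Inserting \eqref{eqJetHyp} in the definition of $W$ and using \eqref{eqSquare} we find
\[
W_k=\tfrac12V_0\Gamma^0_{kl}(e_l)-\tfrac12\big(V^0_k\zeta_0^l(e_l)-V^0_l\zeta_0^k(e_l)\big)=\tfrac12\Theta^0_{kl}(e_l).\qedhere
\]
\end{proof}

Fix a smooth function $\chi$ of $\ell^2/|\psi|^2$, with values in $[0,1]$, which equals $1$ where $\ell\leq\delta_0|\psi|$ and $0$ where $\ell\geq2\delta_0|\psi|$. It is a symbol of order $0$ on $\cU$, and we extend it by zero to $\cA$. The following notation keeps track of the error terms.

\begin{definition}
For $k\in\{0,1\}$ we write $f\in\cE^m_k$ if $f$ is a function on $\cA$ which vanishes where $\ell>2\delta_0|\psi|$, and which on $\cU$ is a sum of at most $C$ terms
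\[
\kappa(y(\psi))\,s(\psi).
\]
Here $s$ is a symbol of order $m$ which is independent of the background, and $\kappa$ is a smooth function on $B$ with $\|\kappa\|_{C^k(B)}\leq C\varepsilon$.
\end{definition}

Note that $f\in\cE^m_k$ implies $|f|\leq C\varepsilon|\psi|^m$, that orders add under products, and that $f\in\cE^m_1$ implies $\partial f\in\cE^{m-1}_0$.

Let $\psi_b$ be the spinor on $(B,b)$ which is given by $\psi_0(y)$ in a spin frame lifting $(f_i)$. There is a unique equivariant map $a:\cG\to\bR^n\otimes\cA$ such that $\hnabla\psi_b=a(\psi_b)$. By \eqref{eqJetHyp} it is given by
\begin{equation}\label{eqA}
a_k(\psi_0(y))=\big(\tfrac14(\beta_{ij}-\beta^0_{ij})(f_k)c_ic_j+\tfrac12(\theta_0^i(f_k)-\delta^i_k)c_i\big)\psi_0(y).
\end{equation}
We extend it to $\cA$ by $a(\psi)=\chi(\psi)a(\pi\psi)$, and define the nonlinear operators
\[
\bD\psi=\hnabla\psi-a(\psi),\qquad
\cD\psi=c_k\bD_k\psi=D\psi-\tfrac n2\psi-c_ka_k(\psi).
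\]
They make sense on every spin $n$-manifold, and $\bD\psi_b=0$ on the background.

\begin{lemma}\label{lemA}
\begin{enumerate}[(i)]
\item We have $a\in\cE^1_1$. In particular, $a$ is Lipschitz on $\cA$ with constant $C\varepsilon$.
\item For $\psi\in\cU$ the vectors $a_k(\psi)$ are tangent to $\cG$ at $\pi\psi$.
\item If a spinor $\psi$ takes values in $\cG$, then at each point the pair $(\Gamma,\zeta)$ determined by $\psi$ is a linear function of $\bD\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{eqA}, \eqref{eqSmall}, and \eqref{eqTangent}. For the third we subtract from \eqref{eqJet} the same formula for $\psi_b$ and get
\begin{equation}\label{eqDPsi}
\bD_k\psi=d\psi_0\big(dy(e_k)-f_k\big)+\tfrac14\big(\omega_{ij}(e_k)-\beta_{ij}(f_k)\big)c_ic_j\psi_0 .
\end{equation}
Since $(u,y)\mapsto u\psi_0(y)$ is a diffeomorphism, $dy(e_k)-f_k$ and $\omega_{ij}(e_k)-\beta_{ij}(f_k)$ are linear functions of $\bD_k\psi$. The components of $\zeta$ and $\Gamma$ are linear in these.
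\end{proof}

\section{A divergence identity adapted to the background}\label{secIdentity}

We measure the distance from $\cG$ by the truncated function
\[
\lhat(\psi)=\min\{\ell(\psi),\delta_0|\psi|\},
\]
which vanishes exactly on $\cG\cup\{0\}$. The main result of this section replaces \eqref{eqWitten} by an identity which is exact on the background.

\begin{theorem}\label{thIdentity}
To each smooth spinor $\psi$ on a Riemannian spin $n$-manifold one can associate a vector field $U$, depending pointwise on $\psi$ and $\nabla\psi$, such that
\begin{equation}\label{eqIdentity}
\divg U=Q(\bD\psi)+F+\tfrac14N(\scal^g+n(n-1)),
\end{equation}
where $\frac12|\psi|^2\leq N\leq2|\psi|^2$ and
\begin{equation}\label{eqError}
|F|\leq C\varepsilon\big(|\bD\psi|^2+\lhat(\psi)^2\big).
\end{equation}
Moreover, $U=0$ where $\psi=0$. On an open set where $\psi$ takes values in $\cG$ we have $N=V$ and $U=\frac12S$, with $S$ formed from the map and the frame determined by $\psi$.
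\end{theorem}

\begin{proof}
We write $T=\bD\psi$, so that
\begin{equation}\label{eqNabla}
\nabla_k\psi=\tfrac12c_k\psi+a_k(\psi)+T_k .
\end{equation}

{\em Step 1. Matching the frame identity.} Set $\tilde\lambda=1+\chi\cdot(\lambda(y)-1)$ and $N=\tilde\lambda|\psi|^2$. In terms of the map and the frame determined by $\psi$, let
\[
U_1=\tfrac12\chi V\Big(\big(y^*(\hat\beta^0_{ij}-\hat\beta_{ij})\big)(e_j)+(n-1)(v_i-v^0_i)\Big)e_i,
\qquad U'=\tilde\lambda W+U_1 .
\]
If $\psi$ takes values in $\cG$, then $U_1=\frac12(S-\lambda S^0)$ by \eqref{eqS}, since the terms with $\omega$ cancel. In this case Lemma~\ref{lemWS} and \eqref{eqSquare} give $U'=\frac12S$ and $N=V$.

For general $\psi$ we have $V(y(\psi))=\lambda|\pi\psi|^2$. Hence \eqref{eqSmall} shows that $\tilde\lambda-1\in\cE^0_1$, and that in an arbitrary spin frame
\[
(U_1)_k=A_{klm}(\psi)\,\nabla_l(y^m(\psi))+Z_k(\psi),\qquad A,Z\in\cE^2_1,\quad A_{klm}=-A_{lkm}.
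\]
Because $A$ is skew, the Hessian of $y^m(\psi)$ does not contribute to the divergence, and
\begin{equation}\label{eqDivU1}
\divg U_1=\partial A_{klm}[\nabla_k\psi]\,\partial y^m[\nabla_l\psi]+\partial Z_k[\nabla_k\psi].
\end{equation}
By \eqref{eqWitten} we also have
\begin{equation}\label{eqDivW}
\divg(\tilde\lambda W)=\tilde\lambda\,Q(a+T)+\partial\tilde\lambda[\nabla_k\psi]W_k+\tfrac14N(\scal^g+n(n-1)).
\end{equation}
We add these equations and insert \eqref{eqNabla}. Since $a\in\cE^1_1$, the result is
\[
\divg U'=Q(T)+F'_0(\psi)+F'_1(\psi)[T]+F'_2(\psi)[T,T]+\tfrac14N(\scal^g+n(n-1)),
\]
with equivariant coefficients $F'_j\in\cE^{2-j}_0$ which do not depend on $(M,g)$.

{\em Step 2. Directions tangent to $\cG$.} Let $\psi\in\cG$ and suppose that all $T_k$ are tangent to $\cG$ at $\psi$. By \eqref{eqTangent} and Lemma~\ref{lemA}(ii) the right hand side of \eqref{eqNabla} is then tangent to $\cG$. So $(\psi,T)$ is realized at a point by a local spinor with values in $\cG$. For this spinor $U'=\frac12S$, and Lemma~\ref{lemFrame} gives
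\[
Q(T)+F'_0+F'_1[T]+F'_2[T,T]=\tfrac12\cQ(\Gamma,\zeta).
\]
By Lemma~\ref{lemA}(iii) the right hand side is homogeneous of degree two in $T$. We conclude that on $\cG$ we have $F'_0=0$, and $F'_1[T]=0$ for tangential $T$.

{\em Step 3. Directions normal to $\cG$.} Now let $\psi=\psi_0(y)$ and let all $T_k$ be normal to $\cG$. Near $\cG$ the functions $A$, $Z$, $y$, and $\tilde\lambda$ factor through $\pi$, so their derivatives at $\psi$ vanish in normal directions. Thus \eqref{eqDivU1} does not depend on $T$, and $\partial\tilde\lambda[\nabla_k\psi]=f_k(\lambda)$. From \eqref{eqDivW} we read off that
\[
F'_1[T]=2\lambda\,Q(a,T)+f_k(\lambda)\langle\psi,T_k-c_kc_lT_l\rangle,
\]
where $Q(\cdot,\cdot)$ is the bilinear form of $Q$. Together with Step 2 this shows that on $\cG$, and for arbitrary $T$,
\[
F'_1[T]=\langle p_k,T_k\rangle
\]
with an equivariant field $p$ whose components are normal to $\cG$. The normal projection at $\pi\psi$ is a symbol of order $0$. Hence \eqref{eqSmall} and Lemma~\ref{lemA}(i) imply that $\chi\cdot(p\circ\pi)\in\cE^1_1$. We define
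\[
(U_2)_k=-\chi(\psi)\langle p_k(\pi\psi),\psi-\pi\psi\rangle,\qquad U=U'+U_2 .
\]
Then $U_2\in\cE^2_1$ vanishes on $\cG$, so $U$ has the properties listed at the end of the theorem. Further, $\divg U_2=\partial(U_2)_k[\nabla_k\psi]$, and at points where $\psi\in\cG$ this equals $-\langle p_k,T_k\rangle$. Therefore \eqref{eqIdentity} holds with
\[
F=F_0(\psi)+F_1(\psi)[T]+F_2(\psi)[T,T],\qquad F_j\in\cE_0^{2-j},
\]
and both $F_0$ and $F_1$ vanish on $\cG$.

{\em Step 4. The derivative of $F_0$ vanishes on $\cG$.} We apply \eqref{eqIdentity} on the background $(B,b)$ to $\psi=\psi_b+s\varphi$, where $\varphi$ is smooth with compact support. Outside the support of $\varphi$ we have $U=\frac12S=0$. Since $\scal^b=-n(n-1)$, it follows that
\[
\int_B\big(Q(\bD\psi)+F\big)\,d\mu^b=0
\]
for all $s$. Both $\bD\psi$ and $F_1(\psi)$ are $O(s)$. Differentiating at $s=0$ we thus obtain $\int_B\partial F_0(\psi_b)[\varphi]\,d\mu^b=0$. Hence $\partial F_0=0$ along $\psi_b$, and by equivariance on all of $\cG$.

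{\em Step 5. The estimate.} We always have $|F_j|\leq C\varepsilon|\psi|^{2-j}$. This proves \eqref{eqError} where $\ell\geq\delta_0|\psi|$, since there $\lhat=\delta_0|\psi|$. Suppose that $\ell<\delta_0|\psi|$. The segment from $\pi\psi$ to $\psi$ lies in $\cU$, and all its points have nearest point $\pi\psi$. The factors $\kappa(y)$ in $F_0$ and $F_1$ are therefore constant along it. Consequently the second derivative of $F_0$ and the first derivative of $F_1$ with respect to arc length on the segment are bounded by $C\varepsilon$. By Steps 3 and 4 and Taylor's formula we get $|F_0|\leq C\varepsilon\ell^2$ and $|F_1|\leq C\varepsilon\ell$, and \eqref{eqError} follows.
\end{proof}

The term $\lhat^2$ in \eqref{eqError} is controlled by the following Hardy inequality. It holds on every spin manifold with the same constant, because the vector field in it is built from the spinor.

\begin{lemma}\label{lemHardy}
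Let $\psi$ be a smooth spinor, let $\xi$ be the vector field with components $\xi_k=\langle\psi,c_k\psi\rangle$, and let $\eta=\lhat(\psi)^2/|\psi|^2$, with $\eta=\delta_0^2$ where $\psi=0$. Then $\eta\xi$ is locally Lipschitz, and almost everywhere
\[
\divg(\eta\xi)\geq\tfrac12\lhat(\psi)^2-C|\bD\psi|^2 .
\]
\end{lemma}

\begin{proof}
The function $\eta$ equals $\delta_0^2$ where $|\psi|$ is small, so it is locally Lipschitz. We have $|\xi|\leq|\psi|^2$, and \eqref{eqNabla} gives
\[
\divg\xi=2\langle\psi,D\psi\rangle\geq(n-C\varepsilon)|\psi|^2-C|\psi||\bD\psi| .
\]
On the set $\{\eta=\delta_0^2\}$ we have $d\eta=0$ almost everywhere. On its complement put $\psi^\perp=\psi-\pi\psi$, so that $|\psi^\perp|=\ell=\lhat$ and
\[
d\eta(\xi)=\frac2{|\psi|^2}\langle\psi^\perp-\eta\psi,\nabla_\xi\psi\rangle,\qquad
\nabla_\xi\psi=\tfrac12\xi\psi+\xi_ka_k+\xi_k\bD_k\psi .
\]
By \eqref{eqTangent} and Lemma~\ref{lemA}(ii), the vector $\psi^\perp$ is orthogonal to $\xi\,\pi\psi$ and to $a_k$. Hence
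\[
\langle\psi^\perp,\xi\psi\rangle=\langle\psi^\perp,\xi\psi^\perp\rangle\geq-|\psi|^2\lhat^2 .
\]
Since also $\langle\psi,\xi\psi\rangle=|\xi|^2\leq|\psi|^4$ and $|a|\leq C\varepsilon|\psi|$, we obtain
\[
d\eta(\xi)\geq-(2+C\varepsilon)\lhat^2-C\lhat\,|\bD\psi| .
\]
In both cases it follows that
\[
\divg(\eta\xi)\geq(n-2-C\varepsilon)\lhat^2-C\lhat\,|\bD\psi| .
\]
As $n\geq3$, the claim follows from Young's inequality.
\end{proof}

\section{Positivity of the mass}\label{secPositivity}

Together with Proposition~\ref{propExistence}, the following result implies Theorem~\ref{thMain}, since every orientable 3-manifold is spin.

\begin{theorem}\label{thPMT}
For each $n\geq3$ there is $\varepsilon>0$ with the following property. Let $(b,V)$ be an $\varepsilon$-round static background. Let $(M,g)$ be a complete connected manifold with $\scal^g\geq-n(n-1)$, whose universal cover is spin, and which has an end asymptotic to $(b,V)$. Then $\cM_{(b,V)}(g)\geq0$. If $\cM_{(b,V)}(g)=0$, then $(M,g)$ is isometric to $(B,b)$.
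\end{theorem}

In the next two lemmas $(M,g)$ is a complete spin manifold with an end $E$ asymptotic to $(b,V)$, and no bound on the scalar curvature is assumed. Since $E$ is simply connected, the asymptotic frame lifts to a spin frame once the orientation has been chosen accordingly. Let $\psi_\infty$ be a smooth spinor which is supported in $E$ and equals $\psi_0(y)$ in this frame near $\rho=0$. By \eqref{eqDPsi} we have $|\bD\psi_\infty|=O(V^{1/2}\rho^\tau)$, and so $\bD\psi_\infty\in L^2$. On the other hand, $\psi_\infty\notin L^2$.

\begin{lemma}\label{lemInequality}
If $\psi=\psi_\infty+\varphi$ with $\varphi\in C^\infty_c$, then
\begin{equation}\label{eqMain}
\begin{split}
\tfrac12(n-1)\omega_{n-1}\cM_{(b,V)}(g)+\int_M|\cD\psi|^2\,d\mu^g
&\geq c\int_M\big(|\bD\psi|^2+\lhat(\psi)^2\big)\,d\mu^g\\
&\quad+\tfrac14\int_MN(\scal^g+n(n-1))\,d\mu^g .
\end{split}
\end{equation}
\end{lemma}

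\begin{proof}
Outside a compact set, $\psi$ takes values in $\cG$ on $E$ and vanishes elsewhere. Hence $\eta\xi$ has compact support, and Lemma~\ref{lemHardy} gives
\[
\int_M\lhat(\psi)^2\,d\mu^g\leq C\int_M|\bD\psi|^2\,d\mu^g .
\]
Near $\rho=0$ the spinor $\psi$ determines the map $\Phi$ and the asymptotic frame. There we have $N=V$ and $U=\frac12S$, so all terms in \eqref{eqIdentity} are integrable. By \eqref{eqFlux} the integral of $\divg U$ is $\frac12(n-1)\omega_{n-1}\cM_{(b,V)}(g)$. Finally, $Q(\bD\psi)=|\bD\psi|^2-|\cD\psi|^2$, and \eqref{eqError} together with the inequality above gives $\int_M|F|\leq\frac12\int_M|\bD\psi|^2$ for small $\varepsilon$. This proves \eqref{eqMain}.
\end{proof}

\begin{lemma}\label{lemSolve}
There are $\varphi_j\in C^\infty_c$ which converge in $L^2$ to a spinor $\varphi$ with $\|\varphi\|_{L^2}\leq\|\cD\psi_\infty\|_{L^2}$, and which satisfy $\cD(\psi_\infty+\varphi_j)\to0$ in $L^2$.
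\end{lemma}

\begin{proof}
Since $g$ is complete, the closure of $D$ on $C^\infty_c$ is skew-adjoint \cite{Wolf}. Therefore $D-\frac n2$ maps its domain bijectively onto $L^2$, with an inverse of norm at most $2/n$. The equation $\cD(\psi_\infty+\varphi)=0$ is equivalent to
\[
\varphi=(D-\tfrac n2)^{-1}\big(c_ka_k(\psi_\infty+\varphi)-c_ka_k(\psi_\infty)-\cD\psi_\infty\big).
\]
By Lemma~\ref{lemA}(i) the right hand side defines a map on $L^2$ with Lipschitz constant $C\varepsilon\leq\frac13$. Its fixed point $\varphi$ lies in the domain of $D$ and satisfies $\|\varphi\|\leq\frac13\|\varphi\|+\frac23\|\cD\psi_\infty\|$. Choose $\varphi_j\in C^\infty_c$ converging to $\varphi$ in the graph norm of $D$. Then $\cD(\psi_\infty+\varphi_j)\to0$, again because $a$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thPMT}]
Assume first that $M$ is spin. We insert $\psi_j=\psi_\infty+\varphi_j$ from Lemma~\ref{lemSolve} in \eqref{eqMain}. The right hand side is non-negative, and letting $j\to\infty$ we obtain $\cM_{(b,V)}(g)\geq0$.

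Suppose that the mass vanishes. Then $\bD\psi_j\to0$ and $\lhat(\psi_j)\to0$ in $L^2$. Since $a$ and $\lhat$ are Lipschitz, the limit $\psi=\psi_\infty+\varphi$ satisfies $\lhat(\psi)=0$ almost everywhere, and
\[
\nabla_k\psi=\tfrac12c_k\psi+a_k(\psi)
\]
weakly. Repeated use of the Sobolev embedding shows that $\psi$ is smooth. At each point either $\psi=0$, or else $\psi\in\cG$ and $|\psi|\geq1$. As $M$ is connected and $\psi\notin L^2$, the second alternative holds everywhere. Thus $\psi$ determines a frame and a map $y:M\to B$, and $\zeta=0$ by Lemma~\ref{lemA}(iii). This means that $y^*b=g$. A local isometry from a complete manifold is a covering map, and $B$ is simply connected. Hence $y$ is an isometry.

In the general case we pass to the universal cover. The simply connected end $E$ lifts to an end with the same mass, which is therefore non-negative. If it vanishes, then the universal cover is isometric to $(B,b)$ and has only one end. So $E$ has only one lift, and $M$ is its own universal cover.
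\end{proof}

\section{Corners and boundaries}\label{secCorners}

The constant $c$ in \eqref{eqMain} does not depend on the metric, and this makes it easy to allow corners. We keep $(b,V)$ as in Theorem~\ref{thPMT}. Let $\Sigma\subset M$ be a compact two-sided hypersurface. We say that $g$ has an {\em admissible corner} along $\Sigma$ if it is smooth up to $\Sigma$ from either side, the induced metrics agree, and the mean curvatures satisfy $H_-\geq H_+$. Here both are computed with respect to the normal pointing from the side $-$ to the side $+$. In Gaussian normal coordinates such a metric is Lipschitz.

\begin{theorem}\label{thCorner}
If $M$ is spin, then Theorem~\ref{thPMT} remains true for metrics which have an admissible corner along $\Sigma$ and satisfy $\scal^g\geq-n(n-1)$ away from $\Sigma$. In the equality case the isometry is of class $C^1$.
\end{theorem}

\begin{proof}
In this proof the constants may depend on $g$, but not on the parameter $s$. The smoothing of Miao \cite[Proposition~3.1]{Miao} gives uniformly Lipschitz smooth metrics $g_s$ which converge uniformly to $g$ as $s\to0$. They agree with $g$ outside the $s$-neighbourhood $\Sigma_s$ of $\Sigma$, and $\scal^{g_s}\geq-C$. We choose $\psi_\infty$ supported away from $\Sigma$. By Lemma~\ref{lemSolve} there are spinors $\psi_s=\psi_\infty+\varphi_s$ on $(M,g_s)$ with $\varphi_s\in C_c^\infty$, $\|\varphi_s\|_{L^2}\leq C$, and $\|\cD\psi_s\|_{L^2}\leq s$.

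We have $|d|\psi_s||\leq|\bD\psi_s|+C|\psi_s|$. The H\"older inequality and the Sobolev inequality on a fixed neighbourhood of $\Sigma$ therefore give
\[
\int_{\Sigma_s}|\psi_s|^2\,d\mu^{g_s}\leq Cs^{2/n}\big(1+\|\bD\psi_s\|^2_{L^2}\big).
\]
For small $s$ it follows from \eqref{eqMain} that
\[
\tfrac12(n-1)\omega_{n-1}\cM_{(b,V)}(g)+Cs^{2/n}\geq\frac c2\int_M\big(|\bD\psi_s|^2+\lhat(\psi_s)^2\big)\,d\mu^{g_s},
\]
so the mass is non-negative.

Suppose that it is zero, and identify the spinor bundles using symmetric square roots. The connection coefficients are uniformly bounded. Hence a subsequence of $\psi_s$ converges, weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$, to a spinor $\psi$ with $\psi-\psi_\infty\in L^2$. It satisfies $\lhat(\psi)=0$ and $\bD\psi=0$ almost everywhere, and so it is locally Lipschitz. As before, $\psi$ takes values in $\cG$. It determines a continuous frame and a locally Lipschitz map $y$ with $dy(e_k)=f_k$ almost everywhere. Thus $y$ is a $C^1$ local isometry, and hence an isometry.
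\end{proof}

\begin{corollary}
Let $(M,g)$ be a complete connected spin manifold with $\scal^g\geq-n(n-1)$ and an end asymptotic to $(b,V)$. Suppose that $\partial M$ is compact and non-empty, with mean curvature $H\leq0$ with respect to the normal pointing into $M$. Then $\cM_{(b,V)}(g)>0$.
\end{corollary}

\begin{proof}
The double of $M$ is spin and has an admissible corner. It has at least two ends, so it is not isometric to $(B,b)$.
\end{proof}

\begin{corollary}
Let $B'\subset B$ be a compact domain bounded by a smoothly embedded sphere. Let $(M',g')$ be a compact connected spin manifold with $\scal^{g'}\geq-n(n-1)$. Suppose that $\partial M'$ is isometric to $(\partial B',b)$, and that its outward mean curvature is pointwise at least that of $\partial B'$. Then $(M',g')$ is isometric to $(B',b)$.
\end{corollary}

\begin{proof}
Replacing $B'$ by $M'$ in $(B,b)$ we obtain a spin manifold with an admissible corner and zero mass. Let $\psi$ and $y$ be as in the proof of Theorem~\ref{thCorner}. On $B\setminus B'$ we have $\bD\psi=\bD\psi_b=0$, so $\varphi=\psi-\psi_b$ satisfies $|\nabla_X\varphi|\leq(\frac12+C\varepsilon)|X||\varphi|$. If $\varphi$ does not vanish identically there, then Gronwall's inequality bounds $|\varphi|^2$ from below by a positive multiple of $\rho^{1+C\varepsilon}$. This contradicts $\varphi\in L^2$, since $n\geq3$. Hence the isometry $y$ is the identity on $B\setminus B'$, and it maps $M'$ onto $B'$.
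\end{proof}

\section{Concluding remarks}\label{secRemarks}

\begin{remark}
The backgrounds in Theorem~\ref{thMain} admit Killing spinors only if $\gamma$ has constant curvature. Indeed, a non-zero solution of $\hnabla\psi=0$ forces $b$ to be Einstein, and then \eqref{eqStatic} gives $\hess^bV=Vb$. Since $V$ attains a minimum, $b$ is hyperbolic and $V$ is a multiple of the hyperbolic cosine of the distance from a point.
\end{remark}

\begin{remark}
Theorem~\ref{thIdentity} shows that the method is quantitative. By \eqref{eqMain} and Fatou's lemma, the mass bounds the $L^2$ norms of $\bD\psi$ and $\lhat(\psi)$ for the spinor $\psi=\psi_\infty+\varphi$ of Lemma~\ref{lemSolve}, with a constant depending only on $n$. We have not tried to estimate the admissible size of $\varepsilon$.
\end{remark}

\begin{remark}
For non-maximal data the set $\cG$, which is a copy of the identity component of $\Spin(n,1)$, should be replaced by that of $\Spin(n,2)$. The position in the background is then no longer a symbol of order $0$ where the slice is strongly boosted, and the estimate \eqref{eqError} does not carry over. We do not address this case here, nor the removal of the spin assumption for $n\geq4$.
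\end{remark}

\appendix

\section{The retraction onto $\cG$}\label{appRetraction}

\begin{proof}[Proof of Lemma~\ref{lemRetraction}]
Let $\psi_+$ and $\psi_-$ be the even and the odd part of $\psi\in\cA$, and consider the cone
\[
\cC=\{tu(1+y)\mid t>0,\ u\in\Spin(n),\ y\in\bR^n\}.
\]
The parameters are recovered smoothly by $t=|\psi_+|$, $u=\psi_+/t$, and $y=\psi_+^{-1}\psi_-$. Hence $\cC$ is an embedded submanifold, on which $u$ and $y$ are homogeneous of degree $0$. The function
\[
q=|\psi_+|^2-|\psi_-|^2=t^2(1-|y|^2)
\]
has no critical points on $\cC$. We have $\cG=\cC\cap\{q=1\}$, and $|\psi|^2=V_0(y)$ is a proper function on $\cG$. This proves the first claim.

For $0\leq s\leq2$ let $\cG_s=\cC\cap\{q=s^2\}$, so that $\cG_s=s\cG$ when $s>0$. The set
\[
\cC\cap\{0\leq q\leq4\}\cap\{\tfrac14\leq|\psi|\leq4\}
\]
is compact, because on it $|y|\leq1$ and $t$ is bounded above and below by positive constants. In this annulus the $\cG_s$ thus form a compact smooth family of submanifolds. By the tubular neighbourhood theorem there is $\delta_0\in(0,\frac16)$ such that the nearest point projection $\pi_s$ onto $\cG_s$ is well defined and smooth near every unit vector within distance $3\delta_0$ of $\cG_s$. The derivatives of $\pi_s$, $u\circ\pi_s$, and $y\circ\pi_s$ at such vectors are bounded independently of $s$.

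If $\psi\in\cU$, then $|\psi|>\frac23$. With $s=1/|\psi|$ we have $\pi=s^{-1}\pi_s(s\,\cdot)$ near $\psi$, and the symbol estimates follow by scaling.
\end{proof}

\section{Existence of nearly round static backgrounds}\label{appStatic}

We recall how Proposition~\ref{propExistence} is obtained from \cite[Theorem~A]{Lee}. Let $G_0$ be a conformally compact Einstein metric with $\ric=-nG_0$ and non-positive sectional curvature, on the interior of a compact manifold $X$ of dimension $n+1\geq4$ with defining function $\rho$. The cited theorem states that every metric on $\partial X$ which is close in $C^{2,\alpha}$ to the one induced by $\rho^2G_0$ is induced by $\rho^2G$ for an Einstein metric $G$ with $\rho^2G\in C^{2,\alpha}(X)$. In the proof \cite[Chapter~8]{Lee}, $G$ is found by the inverse function theorem as the unique solution of a gauge-fixed equation near a reference metric. In particular, $\rho^2G\in C^{2,\alpha}(X)$ depends continuously on the boundary metric.

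We apply this to the hyperbolic metric $G_0=V_0^2dt^2+b_0$ on $S^1\times B$ and to the boundary metric $dt^2+\gamma$, where $\gamma$ is smooth. Both are invariant under the action of $O(2)$ on the circle. The reference metric can be averaged over this group, and then $G$ is invariant by local uniqueness. Thus $G=V^2dt^2+b$, and the Einstein equation for $G$ is equivalent to \eqref{eqStatic}. The solution is smooth in the interior by elliptic regularity, and it is $\varepsilon$-round when $\gamma$ is close enough to $\sigma$. Static solutions were first constructed in this way in \cite{ACD1,ACD2}.

\end{document}
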